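\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{kor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Pos}{\mathcal{P}}
\newcommand{\Out}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\title[Finitely Many Singular Times]{Finitely Many Singular Times for the Porous Medium Equation in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interface of non-negative solutions of $\partial_t\rho=\Delta\rho^m$, $m>1$, in two space dimensions. Outside the initial support, its singular set is shown to be a locally finite union of points and real analytic curves, and each curve occurs at a single instant. The data need not be smooth, non-degenerate or generic. In particular, a compactly supported solution has only finitely many singular times once its waiting times are over. The proof uses the diffusion process of the linearised equation to show that a non-isolated singularity is a collision of two fronts of finite speed. It concludes with a unique continuation theorem for the time of collision.
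\end{abstract}

\maketitle
\tableofcontents

\section{The Porous Medium Equation}
\subsection{Background}

Let $m>1$, and let $\rho$ solve the porous medium equation (PME)
\[ \partial_t\rho=\Delta\rho^m \quad\text{on } (0,\infty)\times\R^n \]
with a non-negative, non-trivial initial value $\rho_0\in L^1\cap L^\infty$. Put $p=m/(m-1)$. In the positivity set $\Pos$, the pressure $v=p\rho^{m-1}$ satisfies
\[ v_t=(m-1)v\Delta v+|\nabla v|^2 . \]
The sections $\Pos(t)$ spread with finite speed, and the boundary of $\Pos$ is called the interface. A point of the interface is \emph{regular} if, near it, $\Pos$ lies on one side of a smooth hypersurface up to which $v$ is smooth with $\nabla v\neq0$. Otherwise it is \emph{singular}.

For $n=1$ a moving front is analytic \cite{Ang88}. In higher dimensions Caffarelli and Friedman \cite{CF80} proved that the moving part of the interface is a H\"older graph. Smoothness for non-degenerate data was obtained for short times in \cite{DH98,Koc99}, for large times in \cite{CVW87,CW90,Koc99}, and for all times under a concavity assumption in \cite{DHL01}. Kienzler \cite{Kie14} showed that Lipschitz small perturbations of a flat front are smooth, with analytic interface. On this basis Kienzler, Koch and V\'azquez \cite{KKV18} proved that local flatness implies smoothness, and that every compactly supported solution is eventually smooth. Their conjecture that monotonicity in a cone of directions suffices was recently confirmed by Liu, Wang and Zhou \cite{LWZ26}.

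These results apply in situations where singularities are absent. At intermediate times singularities are unavoidable. Different parts of the support collide, and holes close. When a hole closes the pressure may fail to be Lipschitz \cite{AG93}, and this can happen in many different ways \cite{AA01,AABL01}. The basic remaining question is how many singularities a general solution can have, and whether they can accumulate.

The same question is central in related problems. For the planar obstacle problem it is answered by Sakai's theorem \cite{Sak91}. For the Stefan problem, Figalli, Ros-Oton and Serra \cite{FRS24} bound the Hausdorff dimension of the set of singular times in low dimensions. Singularities of Hele-Shaw flow are described in \cite{CKM26}. For mean curvature flow the question goes back to White \cite{Whi02}, and recent finiteness results are in \cite{DHS26,MCF26}.

\subsection{Main Results}

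From now on $n=2$. On $\Out=\R^2\setminus\supp\rho_0$ the interface is the graph of the arrival time
\[ T(x)=\sup\{t \mid \rho(t,x)=0\}. \]
Let $\Sigma$ be the set of $x\in\Out$ for which $(T(x),x)$ is singular.

\begin{theo}\label{main}
For every $m>1$, the set $\Sigma$ is a locally finite disjoint union of points and real analytic curves without end points in $\Out$, and $T$ is constant on each curve. In particular, over any compact subset of $\Out$ the interface is regular at all but finitely many times.
\end{theo}

\begin{kor}\label{cor}
Let $\rho_0$ have compact support.
\begin{enumerate}
\item If $\supp\rho_0\subset\Pos(t_1)$, there are only finitely many singular times in $[t_1,\infty)$.
\item If the initial pressure $v_0$ is $C^1$ on the closure of its positivity set, with $v_0+|\nabla v_0|\geq c>0$ there, then there are only finitely many singular times in $(0,\infty)$.
\end{enumerate}
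\end{kor}

Indeed, the interface is regular after some time $t_2$ by \cite[Theorem 2]{KKV18}. In case (1), its part with $t_1\le t\le t_2$ lies over a compact subset of $\Out$. In case (2), the hypothesis of (1) holds for every $t_1>0$ \cite{CVW87}, and the interface is regular for a short time by \cite[Theorem 1.2]{LWZ26}.

Both kinds of components occur: a disc-shaped hole closes at a point, and an annular gap closes along a circle. The restriction to $\Out$ only discards the boundary of the initial support, which may be arbitrarily rough and may wait. We do not classify the isolated singularities, and we make no claim for $n\geq3$.

We shall see that $T$ is semiconcave. Call $x$ \emph{critical} if $0$ is a supergradient of $T$ at $x$. Since $\Sigma$ is closed in $\Out$, Theorem \ref{main} is a consequence of the following statement.

\begin{theo}\label{crit}
\begin{enumerate}
\item $\Sigma$ is the set of critical points of $T$.
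\item Near a critical point that is not isolated, the critical set is a real analytic arc through that point, and $T$ is constant on it.
\end{enumerate}
\end{theo}

Section \ref{s2} is preparatory and proves (1). It uses a transform of Baiocchi--Duvaut type, and maximum principles modelled on Caffarelli's treatment of the Stefan problem \cite{Caf78}; compare also \cite{CKM26}.

Section \ref{s3} shows that a non-isolated critical point is a collision of two fronts of finite speed. The obstacle is that a much faster wave could reach the point exactly at the time of the collision, and such a wave need not be visible in the blow-ups of the interface. We exclude it by playing a lower bound for the diffusion of the linearised equation against an upper bound. This works because $p>1$.

Section \ref{s4} continues the two fronts through each other and compares the result with the true solution. The time of collision turns out to be exponentially close to analytic functions at all small scales, and this forces a unique continuation property. Analyticity comes from the linear theory of \cite{Kie14} and Angenent's parameter trick \cite{Ang90}, localised as in \cite{EPS03}.

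\section{The Potential Equation}\label{s2}
\subsection{The Setting}

We use the following standard facts, see \cite{Vaz07}. The solution is bounded, and smooth in $\Pos$. Bounded local solutions satisfy interior H\"older estimates. The sets $\Pos(t)$ increase and exhaust the plane, and $T$ is locally bounded above and away from zero in $\Out$. Finally, $\Delta v\geq-C/t$ \cite{AB79}.

Fix a point of the interface over $\Out$ and translate it to $(0,0)$. We work in a cylinder $(t_1,t_2)\times B$ around the origin, where $\overline B\subset\Out$, $t_1$ is later than the initial time, and $\rho=0$ near $\{t_1\}\times\overline B$. Estimates are meant near the origin. The positive constants $c,C$ may depend on the solution and on the base point. We have $\Delta v\geq-C$, hence $v_t\geq|\nabla v|^2-Cv$. Integrating along segments, first for positive approximations, gives
\begin{equation}\label{HL}
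v(t,x)\le C\Bigl(v(t',x')+\frac{|x-x'|^2}{t'-t}\Bigr)\quad\text{for } t<t'.
\end{equation}
In particular $v(t,x)\le Cv(t',x)$. We define
\[ h=\rho^m=(v/p)^p=\rho v/p,\qquad w=\int_{t_1}^t h,\qquad q=\frac{\nabla w}{h},\qquad \theta=\frac wh, \]
the last two in $\Pos=\{w>0\}=\{t>T\}$. Then $\Delta w=\rho$, so $D_x^2w$ is continuous by Schauder's estimates, and
\begin{equation}\label{pot}
w_t=(\Delta w)^m .
\end{equation}
Numerical subscripts on $w$ denote spatial derivatives, and those on $q$ and $x$ denote components. The linearised operator $L=\partial_t-(m-1)v\Delta$ satisfies, in $\Pos$,
\begin{equation}\label{lin}
Lh=0,\quad L\nabla w=0,\quad Lw=-(m-1)h,\quad Lv=|\nabla v|^2,\quad L\bigl(w(\cdot+\xi)-w\bigr)\geq0
\end{equation}
for every time-space vector $\xi$. The last inequality expresses the convexity of the $m$-th power. It implies $L\partial_\xi^2w\geq0$.

For a constant vector $q\neq0$, let $V_q=|q|^{-2}(t+q\cdot x)_+$ be the travelling wave and $W_q=\int_{-\infty}^t(V_q/p)^p$ its potential. A solution is \emph{$\mu$-flat} with respect to $V_q$ on a cylinder if $V_q(t-\mu,x)\le v\le V_q(t+\mu,x)$ there. We use \cite[Theorem 1]{KKV18} in the following form.

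\smallskip
\noindent\textbf{Flatness theorem.} \emph{If $\mu$ is small, then on each smaller cylinder with the same final time the interface is a smooth graph, $v$ is smooth up to it, and each derivative of $v-|q|^{-2}(t+q\cdot x)$ is bounded by $C\mu$ in $\Pos$.}

\subsection{Semiconvexity}

\begin{lemma}\label{barrier}
For any $(t_0,y)$, the function $F=\bigl(|x-y|^2+4m(t-t_0)v\bigr)^p$ satisfies $LF\geq0$ in $\Pos\cap\{t>t_0\}$.

Let $f$ be continuous on $[t_0,t]\times\overline B_r(y)$, with $Lf\le0$ in $\Pos$. Suppose that $f\le0$ outside $\Pos$ and at time $t_0$, and that $f\le\kappa$ on the lateral boundary, where $\kappa\geq0$. Then
\[ f(t,y)\le C\kappa\,\bigl((t-t_0)/r^2\bigr)^p\,h(t,y). \]
\end{lemma}
\begin{proof}
Take $(t_0,y)=0$ and write $F=G^p$. We have $LG=4v+4mt|\nabla v|^2$. By the Cauchy--Schwarz inequality, $|\nabla G|^2\le G(4+4mt|\nabla v|^2/v)$. Since $(m-1)(p-1)=1$,
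\[ LF=pG^{p-1}\bigl(LG-v|\nabla G|^2/G\bigr)\geq0 . \]
The maximum principle gives $f\le\kappa r^{-2p}F$.
\end{proof}

\begin{prop}\label{semi}
The function $q$ is bounded, and for small $\xi$
\begin{equation}\label{D}
D_\xi:=w(\cdot+\xi)-w-\xi\cdot\nabla_{t,x}w\geq-C|\xi|^2h .
\end{equation}
The function $T$ is Lipschitz and semiconcave. For $(t,x)\in\Pos$,
\begin{gather}
T(x')\le t-q(t,x)\cdot(x'-x)+C|x'-x|^2, \label{tan}\\
v(t,x)\geq c\,(t-T(x)). \label{nondeg}
\end{gather}
\end{prop}
\begin{proof}
Lemma \ref{barrier} applied to $\pm w_i$ bounds $q$. For $\xi=(k,y)$ we have in $\Pos$
\[ \partial_\xi^2w=\rho\,(k^2v_t+2k\,y\cdot\nabla v)+\partial_y^2w\geq-C|\xi|^2, \]
because $v_t\geq|\nabla v|^2-Cv$. Outside $\Pos$ the function $w$ attains its minimum. Hence $w$ is semiconvex in $(t,x)$, and $-D_\xi\le C|\xi|^2$. By \eqref{lin}, Lemma \ref{barrier} applies to $-D_\xi$ and gives \eqref{D}. In particular $D^2_{t,x}w\geq-Ch$ in $\Pos$.

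For small $z>0$ define $T_z$ by $w(T_z(x),x)=z$. Then $\nabla T_z=-q$. For a unit vector $e$ and $\xi=(\partial_eT_z,e)$ we have $\partial_e^2T_z=-\partial_\xi^2w/h\le C$. Since $T_z\downarrow T$, the claims about $T$ and \eqref{tan} follow.

Let $\vartheta=t-T(x)$ and $r=c\vartheta$. The ball $B_r(x)$ is empty at time $T(x)-\vartheta$. Apply Lemma \ref{barrier} to $h$ between this time and $T(x)+\vartheta/4$. It shows that $v\geq c\vartheta$ at some point of the lateral boundary, say over $x'$. By \eqref{HL}, $w(T(x)+\vartheta/2,x')\geq c\vartheta^{p+1}$. As $|\nabla w|\le Cw_t$, the same bound holds for $w(t,x)$. Now \eqref{nondeg} follows from $w(t,x)\le C\vartheta h(t,x)$.
\end{proof}

The quantity
\[ \F=|x|^2/v \]
is the time scale that the equation attaches to the distance from the origin.

\begin{lemma}\label{scale}
At a point $(-s,x)\in\Pos$ with $s\geq0$,
\[ |x|\geq cs,\qquad \F\geq cs,\qquad \theta\le C\F,\qquad |q|\le C\F/|x| . \]
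\end{lemma}
\begin{proof}
The first two bounds follow from the Lipschitz property of $T$ and from \eqref{HL} with $(t',x')=0$. The other two are trivial unless $\F$ is small. Let $\F,v,\rho,h$ denote the values at the given point, and put $t'=-s-\F$. By \eqref{HL}, $0\le\Delta w(t',\cdot)\le C\rho$ on $B_{4|x|}$. Since $w\geq0$ and $w(t',0)=0$, Harnack's inequality gives $w(t',\cdot)\le C|x|^2\rho=C\F h$ on $B_{2|x|}$. Integration in time yields $\theta\le C\F$. Inequality \eqref{D} with $\xi=(-\F,|x|q/|q|)$ yields $|x||q|\le C\F$.
\end{proof}

Let $K$ be the convex hull of the set of limits of $q$ at the origin. By \eqref{tan} and $\nabla T_z=-q$,
\begin{equation}\label{K}
-\max_{k\in K}k\cdot x-o(|x|)\le T(x)\le-\max_{k\in K}k\cdot x+C|x|^2 .
\end{equation}
Thus $-K$ is the superdifferential of $T$, and the origin is critical if and only if $0\in K$.

\subsection{The Backward Diffusion}

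Starting from a point $(t_0,X_0)\in\Pos$, consider $Z_s=(t_0-s,X_s)$ with
\begin{equation}\label{sde}
dX=2m\nabla v(Z)\,ds+\sqrt{2(m-1)v(Z)}\,d\beta ,
\end{equation}
where $\beta$ is a planar Brownian motion. This is Doob's $h$-transform of the process without drift. By It\^o's formula,
\[ \frac fh(Z_s)+\int_0^s\frac{Lf}{h}(Z_r)\,dr \]
is a local martingale. Taking $f=1$ shows that $v^{-p}$ is a supermartingale, so $Z$ does not reach the interface. We run all processes for a small fixed time $s_0$, and stop them at the time $\zeta$ at which $X$ leaves a small fixed ball around $0$. Then $q(Z_s)$ and $\theta(Z_s)-(m-1)(s\wedge\zeta)$ are bounded martingales. Lemma \ref{barrier} gives, for all $y$ and all stopping times $\nu\le s$,
\begin{equation}\label{mom0}
\E\Bigl(\frac{|X_\nu-y|^2}{v(Z_\nu)}\Bigr)^p\le\Bigl(\frac{|X_0-y|^2}{v(Z_0)}+4ms\Bigr)^p .
\end{equation}

A \emph{diffusion from the origin} is a solution $Z_s=(-s,X_s)\in\Pos$ of \eqref{sde} for $0<s\le s_0$ such that $X_s\to0$ almost surely as $s\to0$. Apply \eqref{mom0} from time $\epsilon$ on with $y=X_\epsilon$, and let $\epsilon\to0$. We find, for stopping times $0<\nu\le s$ and $M>0$,
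\begin{equation}\label{mom}
\E\,\F(Z_\nu)^p\le Cs^p,\qquad \Prob\Bigl(\sup_{r\le s}\F(Z_r)\geq Ms\Bigr)\le CM^{-p},\qquad\Prob(\zeta\le s)\le Cs^p .
\end{equation}
The martingale $q(Z_s)$ has an almost sure limit $q^0\in K$ as $s\to0$. Mixtures of diffusions from the origin are again such diffusions, and so are the processes obtained by conditioning on $q^0$.

\begin{lemma}\label{limit}
Let $P_j\in\Pos$ tend to the origin. The diffusions started at $P_j$, parametrised by $s=-t$, have a subsequence that converges in law to a diffusion from the origin with $\E q^0=\lim q(P_j)$. Every point of $K$ equals $\E q^0$ for some diffusion from the origin.
\end{lemma}
\begin{proof}
Use \eqref{mom0} with $y$ the starting point. As $j\to\infty$, the displacement up to time $s$ is $O(\sqrt s)$ in probability. Since $|X_s|\geq cs$, the expectation of $v^{-p}(Z_s)$ stays bounded for each $s>0$. Hence, with probability close to one, the paths remain in a compact subset of $\Pos$ during $[s,s_0]$, and there the coefficients are smooth and non-degenerate. This gives tightness, and any limit solves \eqref{sde}. The identity for $q^0$ holds because $q$ is a bounded martingale. The last claim follows by mixing.
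\end{proof}

\subsection{Blow-ups and Regular Points}

The rescaling $w\mapsto r^{-p-1}w(r\,\cdot)$, $v\mapsto r^{-1}v(r\,\cdot)$ preserves \eqref{pot}, the bound on $q$, and \eqref{nondeg}. Suppose that
\begin{equation}\label{growth}
v\le C(|x|+|t|).
\end{equation}
Then subsequences of the rescalings converge locally uniformly as $r\to0$, and smoothly where the limit is positive. By \eqref{K} and \eqref{nondeg}, any such blow-up has the positivity set $\Pos_\infty=\{t+\max_{k\in K}k\cdot x>0\}$. Its function $q$ takes values in $K$.

\begin{lemma}\label{blow}
Assume \eqref{growth}, and let $k$ be an exposed point of $K$. For every blow-up and every $s>0$ there is a component $U$ of $\Pos_\infty(-s)$ such that $q=k$ in $\Pos_\infty\cap((-\infty,-s]\times U)$.
\end{lemma}
\begin{proof}
Take a diffusion from the origin with $\E q^0=k$. Then $q^0=k$ almost surely. By \eqref{mom}, for small $r$ there are points at time $-rs$ with $\F\le Crs$ and $q$ close to $k$. At these points $|x|\le Crs$ and $v\geq crs$, by \eqref{growth} and Lemma \ref{scale}. So the blow-up has a point of positivity at time $-s$ where $q=k$. If $e$ exposes $k$, then $(k\cdot e)h-\partial_ew$ is a non-negative solution of $Lf=0$ that vanishes at this point. The strong maximum principle proves the claim.
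\end{proof}

If $q$ is constant, then $w$ is a function of $t+q\cdot x$, and \eqref{pot} shows that it is $W_q$.

\begin{proof}[Proof of Theorem \ref{crit}(1)]
At a regular point $v_t=|\nabla v|^2\neq0$, so $T$ is smooth with $\nabla T\neq0$. Conversely, let $0\notin K$. Then $T(re)\geq cr$ for some direction $e$, and \eqref{HL} with $(t',x')=(cr,re)$ gives \eqref{growth}. The sections of $\Pos_\infty$ are connected. By Lemma \ref{blow}, $K$ consists of a single point $k$, and the blow-up is $W_k$. Together with \eqref{K}, this shows that small rescalings are arbitrarily flat with respect to $V_k$ in a full neighbourhood of the origin. The flatness theorem applies.
\end{proof}

\section{Linear Estimates}\label{s3}

For the rest of the paper, the origin is a critical point and the limit of critical points $x^k\neq0$. After a rotation and passage to a subsequence, $x^k/|x^k|\to e_1$. Semiconcavity at both points gives $|T(x^k)|\le C|x^k|^2$.

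\subsection{The Direction of the Gradient}

\begin{prop}\label{dir}
Let $Z$ be a diffusion from the origin with $\E q^0=0$. Then for small $s$
\begin{equation}\label{angle}
\Prob\Bigl(\sup_{r\le s}\frac{|q_1(Z_r)|\,|X_r|}{r}\geq s^c\Bigr)\le Cs^c .
\end{equation}
Almost surely, $q^0=\lambda e_2$ with $\lambda\neq0$.
\end{prop}
\begin{proof}
We first bound a second derivative. Fix $C_0$ with $D_x^2w+(C_0-1)h\,\mathrm{Id}\geq0$, and put $S=w_{11}/h+C_0\geq1$. The point $\xi_k=(T(x^k)-|x^k|^2,x^k)$ lies in the interior of $\{w=0\}$. Hence $w(\cdot+\xi_k)=0$ near the origin, and there
\[ D_{\xi_k}/h\le C|x^k|^2-x^k\cdot q . \]
By \eqref{lin} and \eqref{D}, $D_{\xi_k}/h+C|\xi_k|^2$ is a non-negative supermartingale. Start it at time $\epsilon$ on the event $|X_\epsilon|\le\epsilon^{1/4}$, and let $\epsilon\to0$. Since $\E q^0=0$, its expectation at any time $s>0$ is at most $C|x^k|^2$. Dividing by $|x^k|^2$ and using Fatou's lemma as $k\to\infty$, we obtain
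\begin{equation}\label{S}
\E\,S(Z_s)\le C .
\end{equation}

Next we turn this into a bound for $w_1$. At a point $(-s,x)$ put
\[ \Lambda=\F/s,\qquad Y=w_1\,s^{p-1}|x|^{1-2p},\qquad\text{so that}\qquad q_1|x|/s=p^p\,Y\Lambda^p . \]
Lemma \ref{scale} gives $\Lambda\geq c$ and $|Y|\le C$. By H\"older continuity, $v\le C|x|^\alpha$ for some $0<\alpha\le\min\{1,2(p-1)\}$. Fix an even integer $N>m$, and set
\[ a=N(p-1)-p>0,\qquad b=N(2p-1)-2p,\qquad \psi=s^{a-\gamma}|x|^{-b},\qquad 0<\gamma<\min\{a,\alpha/2\}. \]
Then $\Phi:=w_1^N\psi/h=p^ps^{-\gamma}Y^N\Lambda^p$. We have $\psi_t\le0$, $\Delta\psi=b^2\psi/|x|^2$ and $|\nabla\psi|=b\psi/|x|$. Young's inequality absorbs the mixed term in $L(w_1^N\psi)$ and leaves
\[ L(w_1^N\psi)\le N(m-1)\,v\,w_1^{N-2}|\nabla w_1|^2\psi . \]
The matrix $D^2_xw+C_0h\,\mathrm{Id}$ is non-negative with trace at most $C\rho$. Therefore $v|\nabla w_1|^2\le CSh^2$. Using also $v\le C(\Lambda s)^{\alpha/2}$, we find
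\[ \frac{L(w_1^N\psi)}{h}\le CS\,Y^{N-2}\Lambda^{1-p}\,v\,s^{-1-\gamma}\le CS\,s^{\alpha/2-\gamma-1}. \]
The function $\Phi$ is bounded for $s$ away from zero, and on the boundary of the stopping ball. Hence
\[ \Phi(Z_s)+C\int_0^{s\wedge\zeta}S(Z_r)\,r^{\alpha/2-\gamma-1}\,dr \]
is a non-negative submartingale. By \eqref{S} its expectation is bounded.

Doob's inequality now shows that $Y^N\Lambda^p\le r^{\gamma/2}$ at all times $r\le s$, outside an event of probability $Cs^{\gamma/2}$. For small $\gamma'>0$, summing \eqref{mom} over dyadic intervals shows that $\Lambda\le r^{-\gamma'}$ at all times $r\le s$, outside an event of probability $Cs^{p\gamma'}$. These two bounds give \eqref{angle}. In particular $q^0_1=0$.

They also give $|X_s|^2=\Lambda vs=o(s)$ almost surely. By \eqref{tan} with $x'=0$,
\begin{equation}\label{qx}
q\cdot x\geq s-C|x|^2\quad\text{at }(-s,x)\in\Pos .
\end{equation}
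Comparing with \eqref{angle}, we see that almost surely $q_2(Z_s)\neq0$ for all small $s>0$. But a continuous martingale that starts at zero is a time-changed Brownian motion, so it has zeros at arbitrarily small positive times. Hence $\Prob(q^0_2=0)=0$.
\end{proof}

\subsection{The Length of the Empty Channel}

Since $0\in K$, there is a diffusion as in Proposition \ref{dir}, and we fix one. Its variable $\lambda$ has mean zero. So there is $\lambda_0>0$ for which both events $\{\pm\lambda\geq\lambda_0\}$ have positive probability. By \eqref{K},
\begin{equation}\label{wedge}
T(x)\le-\lambda_0|x_2|+C|x|^2 .
\end{equation}
By \eqref{angle}, the diffusion rarely meets the axis $\{x_2=0\}$. On the other hand, it can be steered to any occupied point of the axis at a controlled cost.

\begin{lemma}\label{tube}
Let $s$ be small, $\ell=|\log s|$, and $s\le r\le\min\{H/2,R\}$ with $H,R\le\ell^2s$. Suppose that $T(a,0)\le-s$ for some $|a|\le R$. Suppose also that, for one of the two signs,
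\[ v\geq v_*\quad\text{on }[-s,0]\times\{|x_1|\le2R,\ |x_2\mp H|\le r\}. \]
Then
\[ \mathcal C:=\frac Hs\log\ell+\frac Rr+\frac{R^2}{v_*s}\geq c\,\ell . \]
\end{lemma}
\begin{proof}
We treat the upper sign and condition on $\lambda\geq\lambda_0$. Let $s'=\kappa s$ with a small constant $\kappa$. We have $\E\theta(Z_{s'})\geq cs'$, and $\E\theta(Z_{s'})^p\le C(s')^p$ by Lemma \ref{scale} and \eqref{mom}. So with probability at least $c$, the point $Z_{s'}=(-s',y)$ satisfies
\[ \theta\geq cs',\qquad \F\le Cs',\qquad q_2\geq\lambda_0/2 . \]
Lemma \ref{scale} then gives $|y|\le Cs'$ and $v\le Cs'$. Since $\theta\le C(t-T)$, we also have $T(y)\le-(1+c)s'$.

Consider the path that goes vertically from $y$ to height $H$, then horizontally to $x_1=a$, and then vertically to a point at distance $cs'$ below the axis. On both vertical parts
\[ T(x)\le-s'-c(s'+|x_2|). \]
On the first part this follows from \eqref{tan} at $Z_{s'}$ and the Lipschitz bound at $y$. On the last part it follows, for small $\kappa$, from \eqref{wedge} and the Lipschitz bound at $(a,0)$. By \eqref{nondeg}, $v\geq c(s'+|x_2|)$ within distance $cs'$ of these parts, for $t\geq-(1+c)s'$.

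The process without drift is a Brownian motion with clock $2(m-1)\int v\,ds$. Take a segment of length at most $D$, and numbers $\varrho'\le\varrho\le D$ and $0<t_B\le D\varrho$. Start a Brownian motion within $\varrho/2$ of one end. With probability at least $c(\varrho'/\varrho)^2e^{-CD^2/t_B}$, it stays within $\varrho$ of the segment up to time $t_B$ and is then within $\varrho'$ of the other end. If $v\geq\underline v$ on this tube, we may take $t_B=\min\{D\varrho,c\underline v\,t_*\}$. The process without drift then traverses the tube in time at most $t_*$, with probability at least
\[ c(\varrho'/\varrho)^2\exp\bigl(-CD/\varrho-CD^2/(\underline v\,t_*)\bigr). \]
On the horizontal part we take $\varrho=r$ and $\varrho',t_*$ equal to small multiples of $s'$. We cut the vertical parts into $O(\log\ell)$ dyadic pieces. On these, $\varrho$ and $\varrho'$ are small multiples of $s'$, $\underline v\geq cD$, and $t_*=cs'/\log\ell$. The whole path is thus followed within time $cs'$, with probability at least $e^{-C\mathcal C}$.

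The density of the law of $Z$ with respect to the process without drift is the ratio of the final and initial values of $h$. On our event it is at least $c$. Hence, with probability at least $ce^{-C\mathcal C}$, the diffusion meets the axis at a time in $[s',2s']$ and at a point with $|x|\le C\ell^2s$. There $|q_1||x|\geq s'/2$ by \eqref{qx}. According to \eqref{angle}, this probability is at most $Ce^{-c\ell}$.
\end{proof}

For the rest of this section put
\[ \delta=\frac1{40m},\qquad\text{so that}\qquad p(1-40\delta)=1 . \]

\begin{kor}\label{channel}
For large $\ell$ and $0<s\le e^{-\ell/2}$, we have $T(a,0)>-s/2$ whenever $|a|\le\ell^{1-\delta}s$. Moreover, $|q_1|\le C\ell^{\delta-1}$ in $\Pos\cap\{t\le0,\ |x|\le e^{-\ell/2}\}$.
\end{kor}
\begin{proof}
In Lemma \ref{tube} take $H=R=4r=|\log s|^{1-\delta/2}s$. By \eqref{wedge} and \eqref{nondeg}, $v_*=cR$ is admissible. Then $\mathcal C=o(|\log s|)$, so $T(a,0)>-s$ for $|a|\le R$. This implies the first claim. The second follows from \eqref{tan} with $x'=\pm\ell^{1-\delta}|x|e_1$.
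\end{proof}

The next lemma says that if the channel is not much longer than this, the pressure around it is small.

\begin{lemma}\label{gap}
Let $\ell$ be large, $e^{-2\ell}\le s\le e^{-\ell}$ and $s'=\ell^{-3\delta}s$. If $T(a,0)\le-s'/3$ for some $|a|\le\ell^{1+\delta}s'$, then
\[ v(-s,x)\le\ell^{1+20\delta}s\quad\text{for }|x|\le\ell^{1-5\delta}s . \]
\end{lemma}
\begin{proof}
Suppose that this fails at some point. Put $v_*=\ell^{1+20\delta}s$, $r=\ell^{1/2}s$ and $R=\ell^{1-2\delta}s$. By \eqref{HL}, $v\geq cv_*$ on $[-s/2,0]\times\overline B_r(y)$, for a point $y$ with $|y|\le2\ell^{1-5\delta}s$ and $H:=|y_2|\geq2r$.

Each $x$ in the strip $\{|x_1|\le2R,\ |x_2-y_2|\le r\}$ is a horizontal translate, by at most $3R$, of a point $x'\in\overline B_r(y)$. By Corollary \ref{channel}, the effect of this translation on $w$ is bounded in both directions by a time shift of size $C\ell^{\delta-1}R\le s/20$. Hence
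\[ w(-s/4,x)-w(-s,x)\geq w(-3s/10,x')-w(-s/2,x')\geq csv_*^p . \]
By \eqref{HL}, $v\geq cv_*$ on the strip for $-s/4\le t\le0$. Lemma \ref{tube} at the scale $s'/3$ now yields
\[ c\,\ell\le\ell^{1-2\delta}\log\ell+\ell^{1/2}+\ell^{1-21\delta}, \]
which is false.
\end{proof}

\subsection{Linear Growth}

\begin{prop}\label{linear}
The bound \eqref{growth} holds.
\end{prop}
\begin{proof}
It suffices to show $v(0,x)\le C|x|$. Negative times are then covered by \eqref{HL}. Positive times are covered by the supersolutions $A\bigl((|x|^2+r^2)^{1/2}+4mAt\bigr)$ of the pressure equation, which are valid for $4mAt\le r$.

Suppose that $P_j=(0,y^j)\to0$ and $v(P_j)/|y^j|\to\infty$. Then $q(P_j)\to0$ by Lemma \ref{scale}, and $s_j:=\F(P_j)\to0$. Let $Z$ be the diffusion started at $P_j$, and put $Q(s)=\E|q_2(Z_s)|$. We claim that
\begin{equation}\label{Q}
\limsup_{j\to\infty}Q(s)\le C|\log s|^{-\delta}.
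\end{equation}
The limit diffusion of Lemma \ref{limit} then has $\E q^0=0$ and $\E|q_2^0|=0$. This contradicts Proposition \ref{dir}.

By \eqref{mom0}, the estimates \eqref{mom} hold for $Z$ when $s\geq s_j$. Lemma \ref{scale} gives $|q|^2\le C\F/v$, and $1/v$ is a supermartingale. So a diffusion started at any point $P=(t,x)$ with $t\le0$ satisfies, after a time at most $s$,
\begin{equation}\label{Eq}
\E|q|\le C\Bigl(\frac{\F(P)+s}{v(P)}\Bigr)^{1/2}\le C\,\frac{\F(P)+s}{|x|}.
\end{equation}
In particular $Q(s_j)\le C|y^j|/v(P_j)\to0$. Since $q_2$ is a martingale, for $s<\bar s$
\begin{equation}\label{inc}
Q(\bar s)-Q(s)=\E\bigl[\,|q_2(Z_{\bar s})|\,;\ q_2(Z)\text{ has a zero in }[s,\bar s]\,\bigr].
\end{equation}
Let $s_j\le s<\bar s\le2s$, and suppose that all zeros $(-r,x)$ of $q_2$ with $s\le r<\bar s$ satisfy $|x|\geq Mr$. Applying \eqref{Eq} at the first zero, and then \eqref{mom}, bounds \eqref{inc} by $C/M$.

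Now let $\ell$ be a large power of two and $J=[e^{-2\ell},e^{-\ell}]$. If $q_2(-r,x)=0$ with $r\in J$ and $|x|\le\ell^2r$, then \eqref{tan} gives $T(x_1,0)\le-r/2$. Let $r_1$ be the smallest $r\in J$ such that $T(a,0)\le-r/2$ for some $|a|\le\ell^{1+\delta}r$. If there is none, let $r_1=e^{-\ell}$. Put $r_2=\min\{\ell^{3\delta}r_1,e^{-\ell}\}$. We estimate the increase of $Q$ on three parts of $J$, each intersected with $[s_j,\infty)$.

On $[e^{-2\ell},r_1]$ we may take $M=\ell^{1+\delta}$. There are $O(\ell)$ dyadic intervals, so the increase is at most $C\ell^{-\delta}$.

On $[r_1,r_2]$ we may take $M=\ell^{1-\delta}$, by Corollary \ref{channel}. The increase is at most $C\ell^{\delta-1}\log\ell$.

Finally, suppose that $r_2<e^{-\ell}$, and let $s\in[r_2,e^{-\ell}]$. Then $s'=\ell^{-3\delta}s\geq r_1$. Semiconcavity along the axis and $T(0)=0$ give $T(as'/r_1,0)\le-s'/3$, where $a$ belongs to $r_1$. So Lemma \ref{gap} applies, and
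\[ \F\geq\ell^{1-30\delta}s\quad\text{on the circle }|x|=\ell^{1-5\delta}s . \]
By \eqref{mom}, the probability that $Z$ meets these circles during $[r_2,e^{-\ell}]$ is at most
\[ C\ell\cdot\ell^{-p(1-30\delta)}\le C\ell^{-10\delta}. \]
A path that stays inside the circles meets no zero of $q_2$, by Corollary \ref{channel}. Paths that stay outside contribute at most $C\ell^{5\delta-1}$ to \eqref{inc}, since $|q|\le C\F/|x|$.

Altogether $Q$ increases by at most $C\ell^{-\delta}$ on $J$. Summation over $\ell$ proves \eqref{Q}.
\end{proof}

\begin{prop}\label{coll}
There are $\lambda_\pm>0$ such that every blow-up equals $W_{\lambda_+e_2}+W_{-\lambda_-e_2}$ for $t\le0$. Near the origin, $w$ is convex in $x_2$.
\end{prop}
\begin{proof}
Corollary \ref{channel}, \eqref{K} and \eqref{wedge} show that $K$ is a segment $[-\lambda_-,\lambda_+]e_2$ with $\lambda_\pm>0$. Lemma \ref{blow} applies to both end points, and \eqref{qx} tells which half plane belongs to which. This identifies the blow-up.

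Suppose that $w_{22}(P_j)<0$ for points $P_j\to0$ in $\Pos$. Since $w_{22}/h+C_0$ is a non-negative supermartingale, the limit diffusion satisfies $\E\,(w_{22}/h+C_0)(Z_s)\le C_0$. With probability at least $1/2$, however, $Z_s/s$ lies in a fixed compact subset of $\Pos_\infty$, as in the proof of Lemma \ref{blow}. There the blow-up has $w_{22}=\rho$. Hence $w_{22}/h\geq c/s$ on this event, a contradiction for small $s$.
\end{proof}

\section{Non-Linear Estimates}\label{s4}
\subsection{Continuation of a Flat Front}

\begin{lemma}\label{cont}
Let $k\neq0$ be parallel to $e_2$. There is $c>0$ such that the following holds for small $\mu$ and $s$. Let $v$ be $\mu$-flat with respect to $V_k$ on $(-\frac12,-s]\times B_{1/2}$. Then there is a $C\mu$-flat solution $\tilde v$ on $(-c,c)\times B_c$ that equals $v$ for $t\le-s$. Its front $x_2=\gamma(t,x_1)$ extends holomorphically to $\{|t|<cs,\ |x_1|<c\}$, where its first derivatives are $C\mu$-close to those of the front of $V_k$.
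\end{lemma}
\begin{proof}
We may take $k=e_2$. Following \cite{Kie14}, use $y=(x_1,v)$ as coordinates and write $x_2=y_2-t+u(t,y)$. By the flatness theorem, $u$ is smooth up to $y_2=0$, with derivatives of size $C\mu$. It solves
\[ \frac{u_t}{m-1}=y_2\Delta u+\frac{\partial_2u}{m-1}+f[u],\qquad f[u]=-\Bigl(\frac1{m-1}+y_2\partial_2\Bigr)\frac{|\nabla u|^2}{1+\partial_2u}. \]

We recall the linear theory on the half plane, with time measured from the start of a bounded interval. Let $[\,\cdot\,]$ denote the $L^{\bar p}$ average, for a fixed large $\bar p$, over the intrinsic cylinder $(r^2/2,r^2)\times B_r(z)$ of \cite{Kie14}. On this cylinder $y_2\le C\bar r^2$, where $\bar r=r+\sqrt{z_2}$. Put
\begin{align*}
\|U\|_{\mathbf X}&=\|\nabla U\|_\infty+\|\sqrt{ty_2}\,D^2U\|_\infty+\sup_{r,z}\bigl(r\bar r[D^2U]+r^2[y_2D^3U]+r^2[\nabla U_t]\bigr),\\
\|g\|_{\mathbf Y}&=\sup_{r,z}\bigl(r\bar r^{-1}[g]+r^2[\nabla g]\bigr).
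\end{align*}
By \cite[Theorem 2.4]{Kie14}, the solution operator of the linear part with zero initial value is bounded from $\mathbf Y$ to $\mathbf X$. Solutions with bounded gradient are unique, by the energy estimate with the extra weight $\exp(-(1+|y|^2)^{1/4})$. By \cite[Lemma 2.3]{Kie14}, $f$ maps a small ball of $\mathbf X$ analytically into $\mathbf Y$ and vanishes to second order at $0$.

Consider also an expression
\begin{equation}\label{N}
y_2\,A(t,y,\nabla U):D^2U+A_0(t,y,\nabla U),
\end{equation}
whose coefficients are holomorphic in $\nabla U$, bounded together with their $y$-derivatives, and independent of $y$ outside a compact set. It defines a holomorphic map from a small ball of the complexified space $\mathbf X$ into $\mathbf Y$, with norm controlled by the size of the coefficients. This is read off from the norms. For the term $y_2|D^2U|^2$ in its gradient one uses the pointwise bound on $\sqrt{ty_2}\,D^2U$.

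Multiply $u$ by a cutoff that vanishes for early times and away from $y=0$, and that equals one on a fixed neighbourhood $\mathcal U$ of $\{-c\le t\le-s,\ y=0\}$. The product solves the equation on the half plane with an additional source $G$, which is of size $C\mu$ and vanishes in $\mathcal U$. Put $G=0$ for $t>-s$. The contraction principle gives a solution $U$ on a fixed longer time interval, with $\|U\|_{\mathbf X}\le C\mu$. It agrees with $u$ in $\mathcal U$. Transforming back near the origin yields $\tilde v$.

Let $\chi(t,y)$ be a fixed cutoff that equals one near $(0,0)$ and is supported in the interior of $\mathcal U\cup\{t\geq-s\}$ relative to the half plane. For small real $\xi,\omega$ put
\[ U^{\xi,\omega}(t,y)=U\bigl(t+\omega(t+s)_+,\ y+\xi\chi(t,y)e_1\bigr). \]
The change of variables preserves $y_2$, is bounded on $\mathbf X$, and leaves $G$ unchanged. By the chain rule, $U^{\xi,\omega}$ solves the same equation up to a term \eqref{N}. The coefficients of this term are holomorphic in $(\xi,\omega)$ and of size $O(|\xi|+|\omega|)$, uniformly in $s$, and $A_0$ vanishes when $\nabla U=0$.

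The contraction principle therefore extends $(\xi,\omega)\mapsto U^{\xi,\omega}\in\mathbf X$ holomorphically to a fixed complex polydisc, with norm at most $C\mu$. In particular $\nabla U^{\xi,\omega}(0,0)=\nabla U(\omega s,\xi e_1)$ is holomorphic there. Since
\[ \gamma_{x_1}=\partial_1U,\qquad \gamma_t=-\frac{1+(\partial_1U)^2}{1+\partial_2U}\qquad\text{on }y_2=0, \]
the claim follows.
\end{proof}

\subsection{Approximation of a Collision}

For small $|a|$ define the \emph{time of collision}
\[ \tau(a)=\max_yT(a,y), \]
where $y$ ranges over a small fixed interval. If $y$ is a maximiser, we call $(\tau(a),a,y)$ a \emph{ridge point} over $a$. By \eqref{K}, $\tau(a)=o(|a|)$.

For $t<\tau(a)$, the zeros of the convex function $w(t,a,\cdot)$ form a non-empty interval. Let $\rho_\pm$ and $w_\pm$ be the restrictions of $\rho$ and $w$ to the parts above and below this interval, extended by zero. Outside $\Pos$ the functions $w$, $\nabla_{t,x}w$ and $D^2_xw$ vanish. So $\rho_\pm$ are solutions of the PME in $\{t<\tau(x_1)\}$, with potentials $w_\pm$ and pressures $v_\pm$.

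We say that the solution is \emph{$(\eps,\sigma)$-split at $(a,r)$} with slopes $k_\pm$ if the following holds after moving a ridge point over $a$ to the origin and rescaling by $r$:
\begin{equation}\label{split}
|w-W_{k_+}-W_{k_-}|\le\eps\ \text{ on }[-1,\eps^2]\times B_1,\qquad|\tau|\le\sigma\ \text{ on }[-1,1].
\end{equation}
Here $a$ and $r$ are always small enough for the preceding estimates to apply.

\begin{prop}\label{approx}
There are $\eps_*,c,C>0$ with the following property. Let the solution be $(\eps,\sigma)$-split, where $\eps\le\eps_*$, $0<\sigma\le\eps^{10}$ and $|k_\pm\mp\lambda_\pm e_2|\le\eps_*$. Work in the rescaled coordinates, and put $\eta=\exp(-\sigma^{-1/20})$. Then there are holomorphic functions $\tilde\tau,\tilde y$ on the disc $\{|b|<c\}$, bounded by $1$ and real on the real axis, such that for real $|b|<c$:
\begin{enumerate}
\item $T(b,\tilde y(b))\geq\tilde\tau(b)-\eta$, and $T(b,y)\le\tilde\tau(b)+\eta-c|y-\tilde y(b)|$ for $|y|\le c$. In particular $|\tau(b)-\tilde\tau(b)|\le\eta$.
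\item The first condition in \eqref{split} holds at $(b,\sigma^2)$, with $\sigma^{1/20}$ in place of $\eps$ and with slopes within $C\eps^c$ of $k_\pm$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: The continued fronts.} Local averages of $\rho=\Delta w$ are bounded, and $\Delta v\geq-C$. By the local maximum principle for subharmonic functions, $v$ is bounded in the interior. It is therefore uniformly H\"older continuous. Taking backward differences in time in \eqref{split}, we see that $h$ is $C\eps^c$-close to $\partial_t(W_{k_+}+W_{k_-})$ for $t\le0$.

Up to time $-2\sigma$, every vertical line contains a zero of $v$. Thus the fronts of $V_{k_\pm}$ overlap by at most $C\eps^c$ at time $0$. As both pass through the origin, they are $C\eps^c$-close at that time. Together with \eqref{nondeg}, which keeps $v$ zero where the waves are absent, this shows that $v_\pm$ is $C\eps^c$-flat with respect to $V_{k_\pm}$ for $t\le-2\sigma$.

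Apply Lemma \ref{cont} with $s=\sigma^{1/4}$ and $k=\pm\lambda_\pm e_2$. We obtain solutions $\tilde v_\pm$ with fronts $\gamma_\pm$, which by the flatness theorem are uniformly smooth up to their fronts. Let $\tilde\rho_\pm$ be their densities, and put $\tilde w_\pm=w_\pm(-s,\cdot)+\int_{-s}^t\tilde\rho_\pm^{\,m}$. These functions are $C^2$ solutions of \eqref{pot}. The two fronts cross over $b$ at a time $\tilde\tau(b)$ and a height $\tilde y(b)$, both uniformly smooth in $b$.

For a function $g(t,x)$ put
\[ W^g=\sum_\pm\tilde w_\pm(t+g,x),\qquad E=|\nabla g|+|\nabla g|^2+|\Delta g|\max_\pm\tilde v_\pm(t+g,x). \]
With all terms evaluated at $(t+g,x)$, we have $W^g_t=(1+g_t)\sum\tilde\rho_\pm^{\,m}$ and
\[ \Delta W^g=\sum_\pm\tilde\rho_\pm\bigl(1+2\nabla g\cdot\nabla\tilde v_\pm+|\nabla g|^2\partial_t\tilde v_\pm+p^{-1}\tilde v_\pm\Delta g\bigr). \]
Hence, for the equation $w_t=(\Delta w)_+^m$, the function $W^g$ is
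\begin{itemize}
\item a subsolution where $1+g_t\le(1-CE)_+^m$;
\item a supersolution where $1+g_t\geq2^{m-1}(1+CE)^m$;
\item a supersolution where $1+g_t\geq(1+CE)^m$ and at most one of $\tilde\rho_\pm$ is positive.
\end{itemize}
This equation obeys the classical comparison principle. All comparisons below start at time $-s$, when $w=\tilde w_++\tilde w_-$. They take place in balls of a small fixed radius $c'$.

\emph{Step 2: A rough upper bound.} Take $g=|x-y|^2+A(t+s)$ on $B_{c'}(y)$, with a large constant $A$. Then $W^g$ is a supersolution. If $\eps_*$ is small, \eqref{split} shows that it dominates $w$ on the lateral boundary up to time $\eps^2$. Evaluating at the centre gives, near the origin,
\begin{equation}\label{rough}
w\le\sum_\pm\tilde w_\pm(t+A(t+s),x)\quad\text{for }-s\le t\le\eps^2 .
\end{equation}
Since $\tau\le\sigma$, this implies $\tilde\tau\le Cs$. The fronts of $v_\pm$ advance with speed at least $c$ and do not meet before $-2\sigma$, so $\tilde\tau\geq-s+cs$. By interpolation, $|\tilde\tau'|\le1/(4M)$ with $M=cs^{-1/2}$.

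Fix a smooth non-increasing function $\varphi$ that equals $1$ on $[0,\frac12]$, is positive on $[0,1)$, and vanishes on $[1,\infty)$. Put
\[ \psi=e^{-N\varphi},\qquad N=c_1\sqrt M,\qquad \kappa=\frac1{8A},\qquad\eta_0=\psi(1-\kappa), \]
where $c_1$ is a small constant. Since $N=c\sigma^{-1/16}$, we have $C\eta_0\le\eta$.

\emph{Step 3: A sharp lower bound.} Take $g=-(t+s)\psi(|x-y|/c')$ for $-s\le t\le Cs$. Then $g_t=-\psi$ and $E\le CsN^2\psi$, so $W^g$ is a subsolution. On the lateral boundary it equals $w(-s,\cdot)\le w$. Evaluating at the centre gives
\begin{equation}\label{low}
w\geq\sum_\pm\tilde w_\pm(t-\eta_0,x)\quad\text{for }t\le Cs .
\end{equation}
This proves the upper bound for $T$ in (1).

\emph{Step 4: A sharp upper bound.} In this step we move $(\tilde\tau(b),b,\tilde y(b))$ to the origin. The initial time becomes $-s_b$, with $cs\le s_b\le Cs$. The supports of $\tilde v_\pm$ overlap only where $t>-|x|/(4M)$. For $\eta_0\le\eta'\le s_b/2$ define
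\[ \Theta=\begin{cases}\psi\bigl(|x|/(M|t|)\bigr),&t<-\eta',\\1,&t\geq-\eta',\end{cases}\qquad g=A\int_{-s_b}^t\Theta \]
on $[-s_b,\eta']\times B_{c'}$. Then
\begin{equation}\label{g}
0\le g\le C\bigl(\eta'+|x|/M\bigr).
\end{equation}
The function $\Theta$ increases with $t$, and its spatial derivatives are supported where $|x|\le M|t|\le2|x|$. Hence
\[ |\nabla g|\le CN\Theta/M,\qquad|\Delta g|\le CN^2\Theta/(M|x|). \]
Where $\Delta g\neq0$ we have $\max\{|t|,\eta'\}\le2|x|/M$, and therefore $\tilde v_\pm(t+g,x)\le C|x|$. It follows that $E\le Cc_1^2\Theta$, while $g_t=A\Theta$.

For small $c_1$, $W^g$ is thus a supersolution where $\Theta=1$, and also wherever the shifted supports do not overlap. If $\Theta<1$, then $t<-\eta'$ and $|x|<M|t|$. Splitting the integral at $t/(1-\kappa)$ gives
\[ g\le A(s_b\eta_0+2\kappa|t|)\le|t|/2 . \]
Hence $t+g<-|x|/(4M)$, and there is indeed no overlap. On the lateral boundary $\Theta=1$, so $w\le W^g$ there by \eqref{rough}. We conclude that $w\le W^g$.

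With $\eta'=\eta_0$ this gives $w(-2\eta_0,0)=0$, which is the lower bound for $T$ in (1).

For (2), put $d=\sigma^2$ and $\eta'=2\sigma^{1/10}d$. By \eqref{low} and \eqref{g},
\[ |w-\tilde w_+-\tilde w_-|\le C\sigma^{1/10}d^{p+1}\quad\text{on }[-2d,\eta']\times B_{2d}. \]
On this set, $\tilde w_\pm$ is within $Cd^{p+2}$ of the potential of its tangent travelling wave at the origin. The slope of that wave is within $C(\eps^c+s)$ of $k_\pm$, by the flatness of $v_\pm$ at the initial time. By (1), the ridge points over $b$ lie within $C\eta$ of the origin. This proves (2).

\emph{Step 5: Holomorphy.} We now know that $|\tilde\tau|\le2\sigma$. So $\Gamma=\gamma_+-\gamma_-$ satisfies $|\Gamma(0,b)|\le C\sigma$ for real $b$. By the two-constants theorem, $|\Gamma(0,\cdot)|\le C\sigma^{1/2}$ on a smaller complex disc. For $|t|<cs$, the derivative $\Gamma_t$ is close to a negative constant. Since $\sigma^{1/2}\ll s$, Rouch\'e's theorem gives a unique holomorphic root $t=\tilde\tau(b)$ of $\Gamma(t,b)=0$. Finally, $\tilde y=\gamma_+(\tilde\tau,\cdot)$ is holomorphic too.
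\end{proof}

We need this approximation also on very short intervals that are not centred at the origin.

\begin{prop}\label{all}
Let $|a|$ and $d>0$ be small, and let $I=[a-d,a+d]$. Suppose that $a=0$ or that $\osc_I\tau\le d^2$. Then $\osc_I\tau\le Cd^{5/4}$, and Proposition \ref{approx} applies at $(a,d)$ with every sufficiently small positive $\sigma\geq d^{-1}\osc_I\tau$, including this value if it is positive. In particular, there is a holomorphic function $B_I$ on $\{|z-a|<cd\}$ with $|B_I-\tau(a)|\le d$ and
\begin{equation}\label{BI}
|\tau-B_I|\le d\exp\bigl(-(d/\osc_I\tau)^{1/20}\bigr)\quad\text{on }(a-cd,a+cd).
\end{equation}
\end{prop}
\begin{proof}
Fix a small $\eps_0$, and put $\sigma_*=\eps_0^{20}$. By Propositions \ref{linear} and \ref{coll}, the solution is $(\eps_0,\sigma_*^3)$-split at $(0,r_0)$ with slopes $\pm\lambda_\pm e_2$, for some small $r_0$. For $\sigma_0\in[\sigma_*^3,\sigma_*]$ define
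\[ r_{j+1}=\sigma_j^2r_j,\qquad\sigma_{j+1}=\sigma_j^{3/2},\qquad\eps_{j+1}=\sigma_j^{1/20}. \]
Then $r_j=r_0\sigma_0^{4((3/2)^j-1)}$ and $\sigma_j=\sigma_0(r_j/r_0)^{1/4}$. We can choose $\sigma_0$ and $J\geq1$ so that $r_J=d$. We show by induction that the solution is $(\eps_j,\sigma_j)$-split at $(a,r_j)$ for $1\le j\le J$.

Let $x$ and $x'$ be the spatial positions of ridge points over $a$ and $a'$, where $|a'-a|\geq d$. Then
\begin{equation}\label{near}
\tau(a')-\tau(a)\le d\,|a'-a|+C|x'-x|^2 .
\end{equation}
For $a=0$ this holds because the origin is critical. Otherwise it follows from semiconcavity on the segment from $x$ to $x'$, since $T\le\tau(a)+d^2$ at the point of this segment that lies over an end point of $I$.

Apply Proposition \ref{approx} at the scale $r_j$, centred over $0$ if $j=0$ and over $a$ otherwise. Let $b$ be the rescaled position of $a$. Part (2) gives the first condition in \eqref{split} at the scale $r_{j+1}$. Part (1), together with \eqref{near} and $d\le\sigma_j^2$, gives
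\[ \tilde\tau(b\pm\sigma_j^2)-\tilde\tau(b)\le C\sigma_j^4 . \]
Since $\tilde\tau''$ is bounded, $|\tilde\tau'(b)|\le C\sigma_j^2$. Hence $|\tau-\tau(b)|\le C\sigma_j^4$ on $[b-\sigma_j^2,b+\sigma_j^2]$, which gives the second condition in \eqref{split}. The slopes change in total by at most $C\sum\eps_j^c$, and this is less than $\eps_*$ if $\eps_0$ is small. This completes the induction, and the claims follow from the case $j=J$. If $\osc_I\tau=0$, we take $B_I$ constant.
\end{proof}

\subsection{Unique Continuation}

\begin{proof}[Proof of Theorem \ref{crit}(2)]
Put $\phi(r)=\max_{|a|\le r}|\tau(a)|$. We know that $\phi(r)\le Cr^{5/4}$. We claim that $\phi$ vanishes for small $r$. Suppose that it does not.

\emph{Step 1: Vanishing to infinite order.} Write $B_r$ for the function $B_{[-r,r]}$. For $\varrho\le r$ we have
\[ \phi(\varrho)/\varrho\le\min\{C\varrho^{1/4},\phi(r)/\varrho\}\le C\phi(r)^{1/5}. \]
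So \eqref{BI} and the two-constants theorem give
\begin{equation}\label{tele}
|B_\varrho-B_{\varrho/2}|\le C\exp\bigl(-c\varrho^{-1/80}-c\phi(r)^{-1/100}\bigr)\quad\text{on }\{|z|<c_1\varrho\}.
\end{equation}
Let $r\to0$ through powers of two. By Cauchy's estimates, the Taylor coefficients $b_i(r)$ of $B_r$ at $0$ converge to limits $b_i$, faster than any power of $r$. Moreover, each derivative of $B_r$ is bounded on $\{|z|\le c_1r/2\}$, uniformly in $r$.

Write $x^k=(a_k,y_k)$, and choose $r$ with $c_1r/4\le a_k\le c_1r/2$. Let $\eta$ be the error in Proposition \ref{approx} at $(0,r)$. It is smaller than any power of $r$. Since $x^k$ is critical,
\[ T(x)\le T(x^k)+C|x-x^k|^2 . \]
Insert for $x$ the point of the curve $\tilde y$ over $a_k$. Proposition \ref{approx}(1) then shows that
\begin{equation}\label{onridge}
\text{$x^k$ lies within $Cr\eta$ of the curve $\tilde y$.}
\end{equation}
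Inserting the other points of this curve gives $B_r(a)\le B_r(a_k)+C|a-a_k|^2+Cr\eta$. Hence $|B_r'(a_k)|\le C\sqrt\eta$. It follows that
\[ \sum_{i=1}^n i\,b_i\,a_k^{i-1}=O(a_k^n)\quad\text{for every }n. \]
Thus $b_i=0$ for all $i\geq1$, and $b_0=\tau(0)=0$.

\emph{Step 2: A quantitative version.} Since the limits vanish, summation of \eqref{tele} over dyadic $\varrho\le r$ yields
\[ |b_i(r)|(c_1r)^i\le(C(i+1))^{C(i+1)}\exp\bigl(-c\phi(r)^{-1/100}\bigr). \]
The left side is also at most $1$. Use the first bound for $i\le\phi(r)^{-1/200}$ and the second for larger $i$, and sum the series on $\{|z|\le c_1r/2\}$. With \eqref{BI} and the monotonicity of $\phi$, we obtain a constant $c_2\in(0,1)$ such that
\begin{equation}\label{tower}
\phi(c_2r)\le\exp\bigl(-\phi(r)^{-1/300}\bigr)\quad\text{for all small }r.
\end{equation}
In particular $\phi(r)=O(r^n)$ for every $n$.

\emph{Step 3: Propagation of smallness.} Fix a small $r$. Write $\phi=\phi(r)$, $\mu=\exp(-\phi^{-1/300})$ and $d=\phi^\gamma$, with a small constant $\gamma>0$. For $c_2r\le a\le r-d$, let $I$ be an interval with centre $\pm a$ and radius $\varrho=c_2(r-a)$. Then $\osc_I\tau\le2\phi\le\varrho^2$. So Proposition \ref{all} applies, and the error in \eqref{BI} is at most $\mu$.

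The function $B_I$ is bounded by $1$ on its disc, and by $\phi(a)+\mu$ on the radius that points towards $0$. The two-constants theorem gives a fixed $\vartheta\in(0,1)$ with
\[ \phi(a+c\varrho/2)+\mu\le3\bigl(\phi(a)+\mu\bigr)^\vartheta . \]
Start from $a=c_2r$, using \eqref{tower}. Each step reduces $r-a$ by a fixed factor, so $r-d$ is reached after at most $C\gamma|\log\phi|$ steps. If $\gamma$ is small, we conclude that
\[ \phi(r-\phi^\gamma)\le C\exp\bigl(-\phi^{-1/300+C\gamma}\bigr)\le\phi/2 . \]

We iterate this as in Borel's growth lemma, putting $r_0=r$ and $r_{i+1}=r_i-\phi(r_i)^\gamma$. Then $\phi(r_i)\le2^{-i}\phi(r)$, and the total decrement is at most $C\phi(r)^\gamma\le r/2$. Hence $\phi(r/2)=0$. This contradiction proves the claim.

\emph{Step 4: The singular curve.} We now have $\tau=0$ on some interval $[-r,r]$. So Proposition \ref{approx} applies at $(0,r)$ with arbitrarily small $\sigma$. By Montel's theorem, a subsequence of the functions $\tilde y$ converges to a holomorphic function $y_*$ as $\sigma\to0$. In the limit, part (1) of that proposition reads
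\[ T(b,y_*(b))=0,\qquad T(b,y)\le-c|y-y_*(b)| . \]
The points of the graph of $y_*$ are local maxima of $T$, hence critical. The argument for \eqref{onridge} shows that there are no other critical points near the origin. This proves Theorem \ref{crit}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
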